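\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\m}{\mathbf m}
\newcommand{\jj}{\mathbf j}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\vs}{\varsigma}
\newcommand{\pt}{\partial_\theta}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\OP}{\mathrm{OP}}
\newcommand{\Id}{\mathrm{Id}}
\allowdisplaybreaks

\begin{document}

\title[Quasi-periodic patches for the 3D quasi-geostrophic model]{Time quasi-periodic vortex patches for the 3D quasi-geostrophic model}
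\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct vortex patches for the unforced 3D inviscid quasi-geostrophic model that are quasi-periodic in time, with any prescribed number of independent frequencies. They lie near spheroids whose aspect ratio belongs to a set of asymptotically full measure. Their boundary has any prescribed finite regularity, poles included, and the linearized flow grows at most linearly in time. Two difficulties have no planar counterpart. Bands of essential spectrum appear as soon as the horizontal sections turn at different rates. We prevent this by treating the areas of the sections as unknowns. The eigenvalues that remain are dense in an interval, and the perturbation has the same order as the unperturbed operator. We control them through a Fourier integral conjugation on the sphere and the arithmetic of squared Legendre functions.
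\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Eddies in a rapidly rotating and strongly stratified fluid are commonly modelled by the quasi-geostrophic system \cite{Ped},
\begin{equation}\label{QG}
\left\{\begin{array}{ll}
\partial_tq-\partial_2\psi\,\partial_1q+\partial_1\psi\,\partial_2q=0,&(t,x)\in\R\times\R^3,\\[2pt]
\psi=-\frac1{4\pi|\cdot|}*q.&
\end{array}\right.
\end{equation}
Each particle stays in its horizontal plane, while the Newtonian potential couples all the planes. A vortex patch is a solution $q(t)=\mathbf 1_{D(t)}$ with $D(t)$ a bounded domain. The H\"older regularity of the normal to $\partial D(t)$ persists for all times \cite{CMOV}, and a basic question is which recurrent motions such a vortex can perform.

For the planar Euler equations this question has been answered in two stages. The first concerns rigid rotations. They were computed by Deem and Zabusky \cite{DZ}, constructed by Burbea \cite{Burbea}, and studied further in \cite{HMV,HMW,HTZ} among many other works. The second concerns nonlinear superpositions of these waves, which change shape and involve small divisors. Quasi-periodic patches were obtained by Berti, Hassainia and Masmoudi \cite{BHM} near Kirchhoff ellipses. For other planar active scalar equations they are due to Hmidi and Roulley \cite{HR}, Hassainia, Hmidi and Masmoudi \cite{HHM}, and G\'omez-Serrano, Ionescu and Park \cite{GIP}. We refer to \cite{Garcia,Hmidi} for surveys. In these works, as for the axisymmetric leapfrogging rings of \cite{GHH}, the unknown is a curve. For fully three-dimensional flows, KAM methods have produced solutions of the forced Euler equations \cite{BM} and traveling gravity water waves \cite{FMT}. The gluing constructions of \cite{CF,EPT} use vortices with compactly supported velocity and do not give a single patch.

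For \eqref{QG}, ellipsoids remain ellipsoids and form a finite dimensional Hamiltonian system \cite{Meacham,MMF,DRM}. Beyond this family, the first stage was carried out by Garc\'ia, Hmidi and Mateu \cite{GHM}. For each $m\ge2$ they found a curve of $m$-fold rigidly rotating patches bifurcating from a given regular revolution shape. They treated doubly connected shapes in \cite{GHM2}. To our knowledge, no patch other than an ellipsoid was known to deform periodically or quasi-periodically.

The aim of this paper is to carry out the second stage. We work near the spheroids
$$
\mathscr E_a=\big\{x=(x_h,x_3)\in\R^2\times\R:\ a^{-2}|x_h|^2+x_3^2<1\big\},\qquad a>0.
$$
The relevant spectral quantities are
\begin{equation}\label{beta}
\beta_{n,l}(a)=\frac1{2l+1}\int_{\Sp}\frac{|Y_l^n(\sigma)|^2}{1-(1-a^2)\sigma_3^2}\,d\sigma,\qquad |n|\le l,
\end{equation}
where $Y_l^n$ are the normalized spherical harmonics. The fluid in $\mathscr E_a$ turns with angular velocity $\alpha=\beta_{1,1}$, and the $m$-fold curve of \cite{GHM} starts at the angular velocity $\Omega_m=\alpha-\beta_{m,m}$. We superpose $d$ of these waves, whose folds are integers satisfying
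\begin{itemize}
\item[{\bf(H)}] $m_1\ge2$ and $m_{j+1}\ge m_j+2$ for $1\le j<d$.
\end{itemize}
Here is a short form of the result. The complete statement is Theorem \ref{main}.

\begin{theo}\label{intro}
Let $d\ge1$ and $r\ge2$, let $m_1,\dots,m_d$ satisfy {\bf(H)}, and let $I\subset(0,\infty)$ be a compact interval. For small $\e>0$ there is a set $\mathscr C_\e\subset I$, with $|I\setminus\mathscr C_\e|\to0$ as $\e\to0$, such that the following holds. For every $a\in\mathscr C_\e$, the system \eqref{QG} has a patch solution whose boundary stays $O(\e)$-close to $\partial\mathscr E_a$ in $C^r$ and which is quasi-periodic in time with exactly $d$ rationally independent frequencies
$$
\omega_j=m_j\Omega_{m_j}(a)+O(\e^{1/2}),\qquad 1\le j\le d.
$$
Linearized perturbations that preserve the areas of the horizontal sections grow at most linearly in time.
\end{theo}

Let us describe the obstacles and how they are overcome.

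\smallskip\noindent\emph{Essential spectrum.} On a general revolution shape the boundary circle at height $z$ turns with an angular velocity $\nu(z)$, and the $n$-th angular mode of the linearized equation has the band of frequencies $n\nu([-1,1])$. If $\nu$ is not constant, integer combinations of two independent frequencies fall inside these bands. For a spheroid $\nu$ is constant, but nothing forces a perturbed shape to keep this property. We therefore look for solutions in which \emph{all} boundary particles have the same rotation number $\alpha$. This is one equation for each height, and the matching unknown is the area of the section at that height. The linearized relation between the two is an oblique derivative problem that degenerates at the poles. Lemma \ref{iso} shows that it is nevertheless an isomorphism, with no loss of derivatives.

\smallskip\noindent\emph{Dense eigenvalues.} In the frame rotating at speed $\alpha$, the normal displacement obeys $\partial_t\rho=\pt K\rho$, where $K$ is a single layer potential on the moving surface. At the spheroid the frequencies $n\beta_{n,l}$ are dense in $[-\frac12,\frac12]$. The perturbation changes the principal symbol of $K$, so it is much larger than the spectral gaps, even for fixed $n$. After averaging in time, however, $K$ commutes with rotations and is completely integrable. We diagonalize it by a Fourier integral operator, which controls the derivatives in $a$ of all perturbed eigenvalues uniformly.

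\smallskip\noindent\emph{Exact resonances.} Every $n\beta_{n,l}(a)$ is, identically in $a$, a rational combination of the functions $m\beta_{m,m}(a)$ with $|n|\le m\le l$. We compute the coefficients and show that {\bf(H)} excludes all the relations that would obstruct the construction.

\smallskip
Several tools come from earlier work. Regularizing the linearized operator before imposing Melnikov conditions that lose derivatives is the strategy of Baldi, Berti, Haus and Montalto \cite{BBHM}; see \cite{FGN} for linear equations on Zoll manifolds. The use of a single parameter follows \cite{Russ,BBM}, and the use of momentum conservation follows \cite{BFM,FMT}. Approximate inverses go back to Zehnder \cite{Zehnder}; see also \cite{BB}. Appendix \ref{AppC} is a perturbative version of results of Weinstein \cite{Wein} and Colin de Verdi\`ere \cite{CdV}. The separation of variables for the normal modes of an ellipsoidal vortex is classical; see \cite{DSR}.

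Section \ref{S2} sets up the equations and the function spaces, and Section \ref{S3} exhibits the triangular structure of the linearized operator. Section \ref{S4} contains the spectral study. An approximate inverse is built in Section \ref{S5} and used in the iteration of Section \ref{S6}. The full theorem is stated and proved in Section \ref{S7}. Three appendices deal with Legendre functions, layer potentials and axisymmetric operators on the sphere.

\section{Vortex patch equations}\label{S2}

\subsection{Contour dynamics on the sphere}
We identify $\R^2$ with $\mathbb C$, write $J$ for multiplication by $i$, and set $w\wedge w'=Jw\cdot w'$. For $\sigma\in\Sp$ let $\zeta=\sigma_1+i\sigma_2$ and let $\theta$ be the longitude, so that $d\sigma=d\theta\,d\sigma_3$. We parametrize $\partial D$ by
$$
\sigma\in\Sp\longmapsto\big(aZ(\sigma),\sigma_3\big),
$$
with $Z:\Sp\to\R^2$ close to $\zeta$ in $C^1$. Put $X=(Z,\sigma_3)$ and $G(y)=\frac1{4\pi}(a^2|y_h|^2+y_3^2)^{-1/2}$. Inside integrals a prime denotes evaluation at $\sigma'$. Define
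$$
K[Z]\rho=\int_{\Sp}G(X-X')\rho'\,d\sigma',\qquad H[Z]\rho=-\,\mathrm{p.v.}\!\int_{\Sp}J\nabla_hG(X-X')\rho'\,d\sigma'.
$$
The horizontal part of the outward vector surface element is $-aJ\pt Z\,d\sigma$. By the divergence theorem, the velocity $J\nabla_h\psi$ on the boundary equals $aK[Z]\pt Z$. Hence every solution of
\begin{equation}\label{CD}
\partial_tZ=K[Z]\pt Z
\end{equation}
describes the boundary particles of a patch solution of \eqref{QG}. This is the Lagrangian form of the equation in \cite[Section 2]{GHM}. Since $\pt$ is a smooth vector field on $\Sp$, it has no singularity at the poles.

\subsection{Stationary spheroids}
Write $Y_l^n=p_{|n|,l}(\sigma_3)e^{in\theta}$ with $p_{|n|,l}$ real, and set $K_*=K[\zeta]$.

\begin{lem}\label{spec}
We have $K_*Y_l^n=\beta_{n,l}Y_l^n$, with $\beta_{n,l}$ given by \eqref{beta}.
\end{lem}
\begin{proof}
The Fourier transform of $G$ is $(|\xi_h|^2+a^2\xi_3^2)^{-1}$. That of $Y_l^nd\sigma$ is $4\pi(-i)^lj_l(|\xi|)Y_l^n(\xi/|\xi|)$, where $j_l$ is the spherical Bessel function. Therefore
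$$
\big(K_*Y_l^n,Y_{l'}^{n'}\big)_{L^2}=\frac2\pi\,i^{l'-l}\int_0^\infty j_lj_{l'}\,dt\int_{\Sp}\frac{Y_l^n\,\overline{Y_{l'}^{n'}}}{1-(1-a^2)\sigma_3^2}\,d\sigma.
$$
The second integral vanishes unless $n=n'$ and $l-l'$ is even. For even $l-l'$ the first one equals $\frac{\pi}{2(2l+1)}\delta_{ll'}$. This follows from Plancherel's theorem and $2i^lj_l(t)=\int_{-1}^1e^{itx}P_l(x)\,dx$, where $P_l$ is the Legendre polynomial.
\end{proof}

In particular $K_*:H^s\to H^{s+1}$ is an isomorphism, and $e^{i\alpha t}\zeta$ solves \eqref{CD} with $\alpha=\beta_{1,1}$. Since $p_{m,m}$ has a constant sign, $\beta_{m,m}$ is the largest eigenvalue in the angular mode $m$, which is the one used in \cite[Section 6.1]{GHM}. We set
$$
\lambda^0_{n,l}=n\beta_{n,l},\qquad \mu^0=(\lambda^0_{m_j,m_j})_{1\le j\le d},\qquad \m=(m_1,\dots,m_d).
$$

\subsection{Reformulation for quasi-periodic patches}
We look for solutions of \eqref{CD} of the form $e^{i\alpha t}Z(\mu t,\sigma)$, with $Z$ defined on $\T^d\times\Sp$ and $\mu\in\R^d$ unknown. The equation becomes
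\begin{equation}\label{F}
F(Z,\mu):=\D Z+\alpha JZ-K[Z]\pt Z=0,\qquad \D:=\mu\cdot\partial_\f .
\end{equation}
Fix amplitudes $c_1,\dots,c_d>0$ and put
$$
Z=\zeta+\e W,\qquad \F(W,\mu)=\e^{-1}F(Z,\mu),\qquad W_0=\sum_{j=1}^dc_je^{-i\f_j}\bar\zeta^{\,m_j-1}.
$$

Let $\mathsf R_t$ be the rotation of angle $t$ about the vertical axis, and let $\bar\sigma=(\sigma_1,-\sigma_2,\sigma_3)$. We call a real function $\rho$, or a vector field $w$, \emph{even} (sign $+$) or \emph{odd} (sign $-$) if it satisfies both identities on the corresponding line below:
\begin{equation}\label{sym}
\begin{aligned}
\rho(\f+t\m,\sigma)&=\rho(\f,\mathsf R_t\sigma),&\qquad \rho(-\f,\bar\sigma)&=\pm\rho(\f,\sigma),\\
w(\f+t\m,\sigma)&=e^{-it}w(\f,\mathsf R_t\sigma),& w(-\f,\bar\sigma)&=\pm\overline{w(\f,\sigma)}.
\end{aligned}
\end{equation}
Likewise, with $\iota\rho(\sigma)=\rho(\bar\sigma)$, a family of real operators $A(\f)$ is even or odd if
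\begin{equation}\label{symop}
A(\f+t\m)=e^{t\pt}A(\f)e^{-t\pt},\qquad A(-\f)=\pm\iota A(\f)\iota.
\end{equation}
The fields $\zeta$ and $W_0$ are even. If $Z$ is even, then $K[Z]$ is even, while $\pt Z$ and $F(Z,\mu)$ are odd.

We denote the mean in $\f$ by $\av\cdot$ and the mean in $\theta$ by $\av\cdot_\theta$. Three consequences of \eqref{sym} will be used often.
\begin{itemize}
\item On even or odd functions, $\pt=\m\cdot\partial_\f$.
\item Such a function has $\av\rho=0$ if it is odd or if $\av\rho_\theta=0$.
\item The mean $\av w$ of an odd vector field has the form $f(\sigma_3)J\zeta$.
\end{itemize}

\subsection{Function spaces}\label{spaces}
Let $\Lambda=(\frac14-\Delta_{\Sp})^{1/2}$, so that $\Lambda Y_l^n=(l+\frac12)Y_l^n$, and let $H^s=H^s(\Sp)$. Sobolev indices on $\Sp$ are integers. The projection onto the degrees $l\le N$ is $\Pi_N$. The Fr\'echet space of classical pseudo-differential operators of order $j$ on $\Sp$ is $\OP^j$.

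All objects depend on $a$, in a relatively open set $\mathcal O\subset I$. An integer $\kappa\ge1$ will be fixed in Proposition \ref{trans}. For $f=\sum_kf_k(a)e^{ik\cdot\f}$ with values in a normed space, and a width $\vs\ge0$, we use the norm
$$
\sum_{k\in\Z^d}e^{\vs|k|}\sum_{j\le\kappa}\frac1{j!}\sup_{\mathcal O}\|\partial_a^jf_k\|.
$$
It is written $\|f\|_{\vs,s}$ for values in $H^s$, $|f|_{\vs,s\to s'}$ for operators from $H^s$ to $H^{s'}$, and $|f|$ for numbers or matrices independent of $\f$. These norms are submultiplicative and satisfy the usual interpolation and tame product inequalities in $s$.

The constants are chosen in the following order. With $r_0$ the absolute constant of Lemma \ref{layer}, set
$$
\tau=\kappa(d+5),\quad \tau_1=3(\kappa+1)(\tau+1),\quad b=\kappa+1,\quad s_0=\tau_1+4b+r_0+10,\quad M=1000s_0 .
$$
Next, $s_1\ge\max(2M,r+2)$ is taken large enough for Proposition \ref{NF}, and $S=1000s_1$. Then a small $\gamma>0$ is fixed. Finally $\e$ is small in terms of all of these. Constants $C$ may depend on $\gamma$ and on the indices just listed. They never depend on $\e$, $\vs$, $\mathcal O$, or on the numbers $N,\delta$ used below.

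When hypotheses are made at a width $\vs\in[\frac12,1]$, the notation $\|f\|_s\lesssim\|g\|_{s'}$ and its variants mean
$$
\|f\|_{\vs-\vartheta,s}\le C\vartheta^{-C}\|g\|_{\vs,s'}\qquad\text{for all }0<\vartheta\le\tfrac12 .
$$
Thus a fixed number of derivatives in $\f$ is absorbed by $\lesssim$.

Let $\chi$ be smooth and even, equal to $0$ near $0$ and to $1$ outside $(-1,1)$. For every $\mu$ we define
$$
\D^{-1}f=\sum_{k\ne0}\frac{\chi(\gamma^{-1}|k|^\tau k\cdot\mu)}{ik\cdot\mu}f_ke^{ik\cdot\f}.
$$
If $\mu$ is bounded in $C^\kappa$, the multiplier is $O(|k|^{\tau_1})$ in $C^\kappa$. Suppose moreover that
\begin{equation}\label{dio}
|k\cdot\mu(a)|\ge2\gamma|k|^{-\tau}\qquad\text{for }a\in\mathcal O,\ 0<|k|\le N .
\end{equation}
Then $f-\av f-\D\D^{-1}f$ contains only frequencies $|k|>N$, and so
\begin{equation}\label{tail}
\|f-\av f-\D\D^{-1}f\|_s\lesssim N^{-M}\|f\|_s .
\end{equation}

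\begin{defi}
A pair $(W,\mu)$, defined for all $a\in I$, is admissible at width $\vs\in[\frac12,1]$ if $W$ is even and smooth and $[W-W_0,\mu-\mu^0]_\vs\le\e^{1/2}$, where
$$
[w,\hat\mu]_\vs:=\|(1+|\partial_\f|)^{s_1}w\|_{\vs,s_1}+|\hat\mu| .
$$
\end{defi}

\section{Linearized operator}\label{S3}

In this section $Z$ is smooth and close to $\zeta$. We write $K=K[Z]$, $H=H[Z]$ and
$$
T=\pt Z,\qquad F'=\partial_ZF(Z,\mu),\qquad L=\D-\pt K .
$$
The normal displacement produced by a variation $w$ of $Z$ is measured by $w\wedge T$.

\subsection{First representation: the normal component}

\begin{pro}
For every vector field $w$ and every function $u$,
\begin{align}
F'w&=\D w+\mathcal Aw-H(w\wedge T),\qquad \mathcal Aw:=\alpha Jw+w_1HT_2-w_2HT_1,\label{lin}\\
F'(uT)&=(\D u)T+u\,\pt F,\label{tang}\\
(F'w)\wedge T&=L(w\wedge T)-w\wedge\pt F.\label{norm}
\end{align}
\end{pro}
\begin{proof}
Integration by parts gives $K\pt w=-\int(\nabla_hG\cdot T')(w-w')\,d\sigma'$. Hence the variation of $K[Z]\pt Z$ is
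$$
\int\Big[\big(\nabla_hG\cdot(w-w')\big)T'-(\nabla_hG\cdot T')(w-w')\Big]d\sigma'=\int\big((w-w')\wedge T'\big)J\nabla_hG\,d\sigma'.
$$
This proves \eqref{lin}. Since $F$ commutes with composition by $\mathsf R_t$, we have
\begin{equation}\label{FT}
\pt F=F'T=\D T+\mathcal AT,
\end{equation}
and \eqref{tang} follows. Next,
$$
(H\rho)\wedge T=\mathrm{p.v.}\!\int(\nabla_hG\cdot T)\rho'\,d\sigma'=\pt K\rho,\qquad \operatorname{tr}\mathcal A=-\,\mathrm{p.v.}\!\int\partial_{\theta'}\big[G(X-X')\big]d\sigma'=0 .
$$
No boundary term arises, because $G$ is even. The second identity gives $\mathcal Aw\wedge T=-w\wedge\mathcal AT$. Taking the wedge product of \eqref{lin} with $T$ and using \eqref{FT}, we obtain \eqref{norm}.
\end{proof}

\subsection{Second representation: a frame regular at the poles}
The field $T$ vanishes at the poles, so we need a division lemma.

\begin{lem}\label{div}
There are linear operators $\E$ and $\mathfrak t$, bounded from $H^{s+4}$ to $H^s$ for $s\ge0$, such that
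$$
\zeta\cdot\E\rho=\rho\quad\text{if $\rho$ vanishes at the poles},\qquad h=\E(\zeta\cdot h)+\mathfrak t(h)J\zeta\quad\text{for every vector field }h .
$$
The operator $\E$ preserves parity and $\mathfrak t$ reverses it.
\end{lem}
\begin{proof}
Near a pole, use $\zeta$ as a coordinate and take $\int_0^1\nabla\rho(t\zeta)\,dt$. Away from the poles, take $\rho\zeta/|\zeta|^2$. An axisymmetric partition of unity defines $\E\rho$. The field $g=h-\E(\zeta\cdot h)$ is orthogonal to $\zeta$, so it is a multiple of $J\zeta$. Near a pole $g_2$ vanishes on $\{\sigma_1=0\}$, and the factor is $\int_0^1\partial_1g_2(t\sigma_1,\sigma_2)\,dt$. Each operation costs one classical derivative, and $H^{s+4}\subset C^{s+2}$.
\end{proof}

Let $A$ be the trace on $\Sp$ of the horizontal Jacobian matrix of the harmonic extension of $Z$ to the unit ball. Then $T=AJ\zeta$, and $A=\Id$ when $Z=\zeta$. Consequently
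$$
Aw\wedge T=(\det A)\,\zeta\cdot w .
$$
By \eqref{FT}, the matrix $\Gamma=A^{-1}(\D A+\mathcal AA)$ satisfies $\Gamma J\zeta=A^{-1}\pt F$. Applying Lemma \ref{div} to $J$ times each row of $\Gamma$, we get
$$
\Gamma w=(\zeta\cdot w)\Gamma_0+\Gamma_1w .
$$
Here the vector $\Gamma_0$ depends linearly on $\Gamma$, and the rows of $\Gamma_1$ are $J\E\big((A^{-1}\pt F)_i\big)$. Thus $\Gamma_1$ vanishes at a solution. Formula \eqref{lin} now reads
\begin{equation}\label{frame}
A^{-1}F'(Aw)=\D w+\B(Aw\wedge T)+\Gamma_1w,\qquad \B\rho:=\frac{\rho\,\Gamma_0}{\det A}-A^{-1}H\rho .
\end{equation}
The point of this form is that $\B$ has order zero. For even $Z$ it maps even functions to odd vector fields.

\subsection{The linearized operator at the spheroid}
For $|y|<1$ let $V_\rho(y)=\int G(y-\sigma')\rho'\,d\sigma'$, and let $\B_*\rho$ be the trace of $J\nabla_hV_\rho$ from inside the ball.

At $Z=\zeta$, the jump relation shows that $H$ and $-\B_*$ differ by a multiplication operator. Such a difference cancels in \eqref{lin}, so we may replace $H$ by $-\B_*$ there. By Lemma \ref{spec} we have $V_{\sigma_i}=\alpha y_i$ for $i=1,2$, and therefore
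\begin{equation}\label{lin0}
\partial_ZF(\zeta,\mu)w=\D w+\B_*(\zeta\cdot w).
\end{equation}
Comparison with \eqref{frame} shows that, at $Z=\zeta$, $\B=\B_*$ on functions vanishing at the poles.

For $w=e^{-i\f_j}\bar\zeta^{\,m_j-1}$ we have $V_{\zeta\cdot w}=\beta_{m_j,m_j}\operatorname{Re}\big(e^{i\f_j}(y_1+iy_2)^{m_j}\big)$, so that $\B_*(\zeta\cdot w)=i\mu_j^0w$. Hence $W_0$ lies in the kernel of \eqref{lin0} when $\mu=\mu^0$, and
\begin{equation}\label{start}
\|\F(W_0,\mu^0)\|_{1,0}\le C\e .
\end{equation}

The next lemma allows us to prescribe the rotation number at every height. Let $\mathsf X^s$ be the space of axisymmetric functions in $H^s$ that vanish at the poles. Let $\mathsf Y^s$ be the space of vector fields in $H^s$ of the form $f(\sigma_3)J\zeta$.

\begin{lem}\label{iso}
For $s\ge2$ the operator $\B_*:\mathsf X^s\to\mathsf Y^s$ is an isomorphism, and it depends smoothly on $a$.
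\end{lem}
\begin{proof}
Boundedness and smoothness follow from Lemma \ref{layer} and the jump relation. In the variable $x=(ay_h,y_3)$, the function $V_\rho$ is harmonic in $\mathscr E_a$, with boundary value $K_*\rho$. If $\B_*\rho=0$, then $\nabla_hV_\rho\equiv0$ and $V_\rho$ is affine in $x_3$. By Lemma \ref{spec}, $\rho$ is affine in $\sigma_3$. As it vanishes at both poles, it is zero.

Conversely, let $g\in\mathsf Y^s$, and let $v\in H^{s+1/2}(\mathscr E_a;\R^2)$ be the harmonic extension of $-a^{-1}Jg$. By uniqueness $v$ is equivariant under $O(2)$. Hence it is horizontally radial and $\partial_1v_2=\partial_2v_1$. Together with $\Delta v=0$, this shows that $(\partial_3v,-\operatorname{div}_hv)$ is curl free, so it is the gradient of some $v_3\in H^{s+1/2}(\mathscr E_a)$. The field $(v,v_3)$ is curl free and divergence free. It is therefore the gradient of a harmonic function $V\in H^{s+3/2}(\mathscr E_a)$, which is axisymmetric because $v$ is radial.

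The function $\rho=K_*^{-1}(V|_{\partial\mathscr E_a})$ belongs to $H^s$ and satisfies $\B_*\rho=g$. Subtracting an affine function of $\sigma_3$ makes it vanish at the poles without changing $\B_*\rho$.
\end{proof}

\section{Spectral study}\label{S4}

The operator $L$ preserves the space $L^2_\perp$ of functions with $\av\rho_\theta=0$. This space is the orthogonal sum of the tangential space
$$
\mathsf T=\mathsf T^+\oplus\mathsf T^-,\qquad \mathsf T^+=\operatorname{span}\{\operatorname{Re}\zeta^{m_j}\},\qquad \mathsf T^-=\operatorname{span}\{\operatorname{Im}\zeta^{m_j}\},
$$
and of the harmonics $Y^n_l$ indexed by the set of normal modes
$$
\mathcal N=\{\jj=(n,l):1\le|n|\le l\}\setminus\{(\pm m_j,m_j):1\le j\le d\}.
$$
We give $\mathsf T$ the index $\jj=\mathbf 0$, with the convention that $n=l=0$ and that every frequency with index $\mathbf 0$ is zero. The small divisors are perturbations of
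$$
k\cdot\mu^0-\lambda^0_\jj+\lambda^0_{\jj'},\qquad (k,\jj,\jj')\in\mathcal Z .
$$
Here $\mathcal Z\subset\Z^d\times(\mathcal N\cup\{\mathbf 0\})^2$ consists of the triples with $k\ne0$, together with those for which $k=0$, $n=n'$ and $l\ne l'$.

\subsection{Relations between the frequencies}
By \eqref{beta},
\begin{equation}\label{stiel}
\lambda^0_{n,l}(a)=\int_{-1}^1\frac{\varpi_{n,l}(x)\,dx}{1-(1-a^2)x^2},\qquad \varpi_{n,l}:=\frac{2\pi n}{2l+1}\,p_{|n|,l}^2 .
\end{equation}
Each $\varpi_{n,l}=-\varpi_{-n,l}$ is an even polynomial with $L^1$ norm $|n|/(2l+1)$. The polynomial $\varpi_{m,m}$ is a nonzero multiple of $(1-x^2)^m$, so the $\varpi_{m,m}$, $m\ge1$, are linearly independent. Lemma \ref{leg} gives, for $1\le n\le l$,
\begin{equation}\label{clausen}
\varpi_{n,l}=\sum_{m=n}^l(-1)^{m-n}e_{n,l}(m)\,\varpi_{m,m},\qquad e_{n,l}(m)=\frac nm\binom{l+m}{2m}\binom{2m}{m-n}.
\end{equation}
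We set $e_{n,l}(m)=0$ outside $[n,l]$. Let $\mathsf S=\{m_1,\dots,m_d\}$ and $\mathsf V=\operatorname{span}\{\varpi_{m,m}:m\in\mathsf S\}$.

\begin{lem}\label{arith}
Assume {\bf(H)}. If $\jj\in\mathcal N$, then $\varpi_\jj\notin\mathsf V$. If $\jj,\jj'\in\mathcal N$ are distinct, then $\varpi_\jj-\varpi_{\jj'}\notin\mathsf V$.
\end{lem}
\begin{proof}
All intervals in this proof are intervals of integers. If $\varpi_{n,l}\in\mathsf V$, then $[|n|,l]\subset\mathsf S$. By {\bf(H)} this forces $|n|=l\in\mathsf S$, which proves the first claim.

For the second claim it remains to exclude $\varpi_{n,l}\pm\varpi_{n',l'}\in\mathsf V$ for distinct normal modes with $1\le n\le n'$. Such a relation implies
\begin{equation}\label{equal}
e_{n,l}(m)=e_{n',l'}(m)\qquad\text{for all }m\notin\mathsf S .
\end{equation}
In particular, the symmetric difference of $[n,l]$ and $[n',l']$ lies in $\mathsf S$. Neither interval is contained in $\mathsf S$, so they meet, and {\bf(H)} gives $n'-n\le1$ and $|l-l'|\le1$. For $n\le m\le l$ we have
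$$
\frac{e_{n,l+1}(m)}{e_{n,l}(m)}=\frac{l+1+m}{l+1-m}>1,\qquad \frac{e_{n+1,l}(m)}{e_{n,l}(m)}=\frac{n+1}n\cdot\frac{m-n}{m+n+1}.
$$
Both ratios increase strictly with $m$.

If $n'=n$, the coefficients differ at every point of the longer interval. That interval then lies in $\mathsf S$, which is impossible.

If $n'=n+1$, then $n\in\mathsf S$ and $n+1\notin\mathsf S$. At $m=n+1$ the second ratio is $\frac1{2n}<1$, so \eqref{equal} forces $l'=l+1$. Then $l+1\in\mathsf S$ and $l\notin\mathsf S$. The strictly increasing function $e_{n+1,l+1}/e_{n,l}$ thus equals $1$ at both $n+1$ and $l$, whence $l=n+1$. But its value there is $\frac{2n+3}{2n}\ne1$.
\end{proof}

\subsection{Transversality}
Let $l_0$ be the integer of Lemma \ref{diag}, which depends only on $I$. Let $\mathcal Z_0\subset\mathcal Z$ be the set of triples with $k\ne0$ or $\min(l,l')<l_0$.

\begin{pro}\label{trans}
There are $\kappa\ge1$ and $c>0$ such that, for all $a\in I$ and $(k,\jj,\jj')\in\mathcal Z_0$,
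$$
\max_{0\le j\le\kappa}\big|\partial_a^j(k\cdot\mu^0-\lambda^0_\jj+\lambda^0_{\jj'})(a)\big|\ge c(1+|k|).
$$
The same holds for $k\cdot\mu^0+k_0\alpha$, with $(k,k_0)\in\Z^{d+1}$ and lower bound $c(|k|+|k_0|)$.
\end{pro}
\begin{proof}
Suppose the first claim fails. Then there are points $a_i$ and triples $(k_i,\jj_i,\jj_i')$ such that the $i$-th divisor, divided by $1+|k_i|$, has all its derivatives of order at most $i$ bounded by $1/i$ at $a_i$. By \eqref{stiel}, these normalized divisors are the transforms of a bounded sequence of even measures on $[-1,1]$. Along a subsequence, $a_i$ converges and the measures converge weakly. The transforms then converge on $I$ with all their derivatives. The limit is analytic on $(0,\infty)$ and has a zero of infinite order, so it vanishes identically. Expanding it at $a=1$ shows that all even moments of the limit measure vanish. Hence this measure is zero.

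If $|k_i|\to\infty$, the limit measure has a nonzero density in $\mathsf V$, a contradiction. Otherwise we may assume that $k_i=k$ is constant, and that each of $\jj_i,\jj'_i$ either is constant or has degree tending to infinity. By Lemma \ref{leg}, a mode of the second kind contributes nothing near $x=1$. Therefore
$$
\sum_jk_j\varpi_{m_j,m_j}=\varpi_\jj-\varpi_{\jj'},
$$
where an escaping mode is replaced by $\mathbf 0$ and $\varpi_{\mathbf 0}=0$. Lemma \ref{arith} gives $\jj=\jj'$, and then $k=0$. But for $k=0$ the two modes are distinct normal modes, and one of them has degree less than $l_0$ and does not escape. So $\jj\ne\jj'$, a contradiction.

The last claim follows in the same way, since $\alpha=\lambda^0_{1,1}$ and $1\notin\mathsf S$.
\end{proof}

\subsection{Reduction up to a smoothing remainder}
Let $\mathsf G(\f)$ multiply $Y^{\pm m_j}_{m_j}$ by $e^{\pm i\f_j}$ and fix the other harmonics. After conjugation by $\mathsf G$, the symmetries \eqref{sym} and \eqref{symop} keep their form, except that rotations act trivially on $\mathsf T$. In this \emph{reduced frame} we use the words even and odd in the modified sense. Two facts follow.
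\begin{itemize}
\item The mean of an odd function belongs to $\mathsf T^-$.
\item The mean of an odd operator couples only indices with $n=n'$. Its diagonal entries on $\mathcal N$ are purely imaginary and odd in $n$, and it maps $\mathsf T^\pm$ into $\mathsf T^\mp$.
\end{itemize}
For a real sequence $\lambda=(\lambda_\jj)_{\jj\in\mathcal N}$, odd in $n$, we write $i\lambda$ for the diagonal operator with entries $i\lambda_\jj$, extended by zero on $\mathsf T$.

\begin{pro}\label{NF}
Let $s_1$ be large enough. To each admissible pair $(W,\mu)$ one can associate such a sequence $\lambda$, an odd operator $R(\f)$ in the reduced frame, and an invertible operator $\Psi(\f)$ on $L^2_\perp$ with $\Psi\mathsf G^{-1}$ even. They are defined for all $a\in I$ and have the following properties.
\begin{enumerate}
\item $|\lambda_\jj-\lambda_\jj^0|\le C\e$. Moreover $|\lambda_{n,l}(a)-\lambda_{n,l'}(a)|\ge c_0l^{-2}$ for $l'>l\ge l_0$, where $c_0>0$ depends only on $I$.
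\item $|R|_{\vs,-M\to M}\le C(\e+|\mu-\mu^0|)$. In these norms, $R$ and the $\lambda_\jj$ are Lipschitz functions of $(W,\mu)$ with respect to $[\cdot,\cdot]_\vs$, with constant $C$.
\item $|\Psi^{\pm1}-\mathsf G^{\pm1}|_{\vs,s+b\to s}\le C\e$ for $0\le s\le2M$.
\item If \eqref{dio} holds on $\mathcal O$, then on $\mathcal O$
$$
\Psi^{-1}L\Psi=\D-i\lambda-R+\mathcal T,\qquad |\mathcal T|_{\vs,s+2b\to s}\le CN^{-M}\quad(0\le s\le2M).
$$
\end{enumerate}
For fixed $(a,\f)$, the operator norms of $\Psi^{\pm1}$ and $N^M\mathcal T$ on $L^2_\perp$ are at most $C$.
\end{pro}
\begin{proof}
\noindent$\bullet$ {\bf Step 1:} \emph{Averaging in $\f$.}
For real symmetric operators $V\in\OP^{-i}$ and $V'\in\OP^{-j}$ we have
$$
[\pt V,\pt V']=\pt\{V,V'\},\qquad\{V,V'\}:=V\pt V'-V'\pt V .
$$
The operator $\{V,V'\}$ is real and symmetric. It lies in $\OP^{-i-j}$, because the leading symbols cancel.

Let $\mathcal V=\pt(V_1+\dots+V_{3M})$, with real symmetric $V_j(\f)\in\OP^{-j}$ to be chosen. We have
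$$
e^{-\mathcal V}Le^{\mathcal V}=\D+\int_0^1e^{-t\mathcal V}(\D\mathcal V)e^{t\mathcal V}dt-e^{-\mathcal V}\pt Ke^{\mathcal V}.
$$
Expand the right-hand side in iterated commutators by Taylor's formula. Give degree $1$ to $K$ and degree $j$ to $V_j$ and $\D V_j$, and let degrees add under brackets. The part of degree $j\le3M$ is $\pt(\D V_j-K_j)$. Here $K_1=K$, and for $j\ge2$, $K_j\in\OP^{-j}$ is a finite sum of iterated brackets of $K$, $V_i$ and $\D V_i$ with $i<j$. We define recursively
$$
V_j=\D^{-1}K_j,\qquad\text{and then}\qquad P=\sum_{j\le3M}\av{K_j}.
$$
The $K_j$ are even and the $V_j$ are odd. Thus $P$ is real and symmetric, and it commutes with rotations and with $\iota$. We obtain
$$
e^{-\mathcal V}Le^{\mathcal V}=\D-\pt P-R_1+\mathcal T_1,\qquad \mathcal T_1=-\pt\sum_j\big(K_j-\av{K_j}-\D\D^{-1}K_j\big).
$$
The remainder $R_1$ is a sum of operators in $\OP^{-3M}$ and of integrals of their conjugates by $e^{t\mathcal V}$. Each of its terms contains a factor $V_i$ or $\D V_i$.

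We have used finitely many compositions, each continuous for the seminorms of $\OP^j$. We have also applied $\D^{-1}$ finitely many times, each application costing a fixed number of derivatives in $\f$. By Lemma \ref{layer}, $K-K_*=O(\e)$ in any given seminorm and with any given number of derivatives in $\f$, once $s_1$ is large. Since $\D^{-1}K_*=0$, the same holds for $V_j$ and $P-K_*$. It follows that $R_1=O(\e)$ from $H^s$ to $H^{s+3M}$, for $s$ in any given bounded range. Under \eqref{dio}, $\mathcal T_1$ contains only frequencies $|k|>N$, so it is $O(N^{-M})$ on these spaces. The multiplier of $\D^{-1}$ is smooth in $\mu$ with polynomial bounds in $k$. Hence the same argument gives Lipschitz dependence on $(W,\mu)$.

\smallskip\noindent$\bullet$ {\bf Step 2:} \emph{Diagonalization.}
Lemma \ref{diag} gives $U^{-1}PU=P^\flat+P^\sharp$, with $P^\flat Y_l^n=\tilde\beta_{n,l}Y_l^n$ and $P^\sharp\in\OP^{-3M-1}$. Enlarging $s_1$ if necessary, we deduce from the smooth dependence stated there that $P^\flat-K_*$ and $P^\sharp$ are $O(\e)$ and Lipschitz in $(W,\mu)$. We also get $|U^{\pm1}-\Id|_{s+b\to s}\le C\e$. Set
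$$
\lambda_{n,l}=n\tilde\beta_{n,l},\qquad\Psi=e^{\mathcal V}U\mathsf G .
$$
Property (1) holds because $\pt(P^\flat-K_*)=O(\e)$ on $L^2$, and by \eqref{gap}. Property (3) is clear.

The operator $\mathsf G^{-1}(\D-\pt P^\flat)\mathsf G$ differs from $\D-i\lambda$ by a diagonal operator on $\mathsf T$, with entries $\pm i(\mu_j-m_j\tilde\beta_{m_j,m_j})$. We put this operator into $R$, together with the conjugates of $R_1$ and $\pt P^\sharp$. Finally, $\mathcal T$ is the conjugate of $\mathcal T_1$ by $U\mathsf G$. Conjugation by $U$ costs at most $2b\le M$ derivatives in our norms, and none for fixed $a$. This proves (2), (4) and the last assertion.
\end{proof}

\subsection{The approximate kernel}
Set
$$
v_j=\partial_{\f_j}W\wedge T,\qquad v_j^\perp=v_j-\av{v_j}_\theta .
$$
These functions are odd. For an admissible pair, $v_j=-c_j\operatorname{Im}(e^{i\f_j}\zeta^{m_j})+O(\e^{1/2})$. Hence, in the norm $\|\cdot\|_{\vs,s_0}$,
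\begin{equation}\label{basis}
\Psi^{-1}v_j^\perp=-c_j\operatorname{Im}\zeta^{m_j}+O(\e^{1/2}).
\end{equation}

\begin{lem}\label{ker}
If $(W,\mu)$ is admissible and \eqref{dio} holds, then
$$
\|\av{v_j}_\theta\|_{s_0}+\|Lv_j^\perp\|_{s_0}\lesssim\|\F(W,\mu)\|_{s_1}+N^{-M}.
$$
\end{lem}
\begin{proof}
Since $F'\partial_{\f_j}W=\partial_{\f_j}\F$, formula \eqref{norm} gives
$$
Lv_j=\partial_{\f_j}\F\wedge T+\e\,\partial_{\f_j}W\wedge\pt\F .
$$
Moreover $\D\av{v_j}_\theta=\av{Lv_j}_\theta$, and the odd function $\av{v_j}_\theta$ has zero mean in $\f$. The bound on $\av{v_j}_\theta$ follows from \eqref{tail}, and the bound on $Lv_j^\perp$ follows by subtraction.
\end{proof}

\section{Approximate inverse}\label{S5}

The remainder $R$ will be removed gradually during the nonlinear iteration. The next definition records what is available at a given step.

\begin{defi}\label{red}
Let $0<\delta<1$ and $N=\delta^{-1/M}$. An admissible pair is $\delta$-reduced on $\mathcal O$ if, on $\mathcal O$,
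\begin{equation}\label{conj}
\Phi^{-1}(\D-i\lambda-\Pi_NR\Pi_N)\Phi=\D-i\tilde\lambda-B-E,\qquad\tilde\lambda=\lambda+y,
\end{equation}
with the following properties.
\begin{enumerate}
\item $\Phi$ is even and $E$ is odd in the reduced frame. Both $\Phi-\Id$ and $E$ are unchanged by composition with $\Pi_N$ on either side, and
$$
|E|_{\vs,0\to0}\le\delta^{3/5},\qquad|\Phi^{\pm1}-\Id|_{\vs,s\to s}\le\e^{1/4}\quad(0\le s\le s_0).
$$
\item The sequence $y$ is real, odd in $n$ and defined on all of $I$, with $|y_{n,l}|\le\e^{1/4}l^{-3}$.
\item $B$ is independent of $\f$, maps $\mathsf T^+$ into $\mathsf T^-$, vanishes on $(\mathsf T^+)^\perp$, and satisfies $|B|\le\e^{1/4}$. In particular $B^2=0$.
\item For $a\in\mathcal O$ and $(k,\jj,\jj')\in\mathcal Z$ with $|k|,l,l'\le N$,
\begin{equation}\label{mel}
\big|(k\cdot\mu-\tilde\lambda_\jj+\tilde\lambda_{\jj'})(a)\big|\ge2\gamma(|k|+l+l')^{-\tau}.
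\end{equation}
\end{enumerate}
\end{defi}

Note that \eqref{mel} contains \eqref{dio}, and that $N^{s_0}=\delta^{-1/1000}$. Throughout this section $(W,\mu)$ is $\delta$-reduced on $\mathcal O$, and the unknowns are estimated on $\mathcal O$.

\subsection{The normal equation}

\begin{lem}\label{solveL}
There is a linear map $\mathcal S:h\mapsto(\rho,\hat\mu)$, defined on odd functions with $\av h_\theta=0$, such that $\rho$ is even, $\av\rho_\theta=0$, $\hat\mu\in\R^d$, and
\begin{align}
\|\rho\|_s+|\hat\mu|&\lesssim\|h\|_s+\|W\|_{s+s_0}\|h\|_{s_0},\qquad s_0\le s\le S,\label{S1est}\\
\|L\rho+\hat\mu\cdot v^\perp-h\|_{s_0}&\lesssim\delta^{0.59}\|h\|_{M+s_0}.\label{S2est}
\end{align}
\end{lem}
\begin{proof}
\noindent$\bullet$ {\bf Step 1:} \emph{A solution in $L^2$.}
Let $\Theta=\Psi\Phi$. By Proposition \ref{NF} and \eqref{conj},
\begin{equation}\label{LT}
L\Theta-\Theta(\D-i\tilde\lambda-B)=-\Theta E-\Psi(R-\Pi_NR\Pi_N)\Phi+\Psi\mathcal T\Phi .
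\end{equation}
The right-hand side has norm at most $CN^b\delta^{3/5}\le C\delta^{0.59}$ from $H^{3b}$ to $L^2$.

By \eqref{basis}, the vectors $\av{\Theta^{-1}v_j^\perp}$ form a basis of $\mathsf T^-$ close to a fixed one. Also $\av{\Theta^{-1}h}\in\mathsf T^-$. Hence there is a unique $\hat\mu$ such that
$$
x=\Theta^{-1}(h-\hat\mu\cdot v^\perp)
$$
has zero mean, and $|\hat\mu|\le C\|h\|_{s_0}$.

Let $x_N$ be the part of $x$ with frequencies $|k|\le N$ and degrees $l\le N$. On the modes with $0<|k|\le N$ and $l\le N$, the operator $\D-i\tilde\lambda-B$ is invertible by \eqref{mel}. On $\mathsf T$ its inverse is $(ik\cdot\mu)^{-1}+(ik\cdot\mu)^{-2}B$. The inverse is $O((|k|+l)^{\tau_1})$ in $C^\kappa$. Since $s_0\ge\tau_1+4b$, the function $z=(\D-i\tilde\lambda-B)^{-1}x_N$ satisfies $\|z\|_{3b}\lesssim\|h\|_{s_0}$.

Since $(\Id-\Pi_N)\Phi^{-1}=\Id-\Pi_N$, we also have $\|x-x_N\|_b\lesssim N^{-M}\|h\|_{M+s_0}$. Therefore $\rho^{(0)}=\Theta z$ and $e^{(0)}=L\rho^{(0)}+\hat\mu\cdot v^\perp-h$ satisfy
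$$
\|\rho^{(0)}\|_0\lesssim\|h\|_{s_0},\qquad\|e^{(0)}\|_0\lesssim\delta^{0.59}\|h\|_{M+s_0}.
$$

\noindent$\bullet$ {\bf Step 2:} \emph{Regularity on the sphere.}
On even functions $\pt=\m\cdot\partial_\f$. Hence \eqref{tame} gives
\begin{equation}\label{gain}
\|\D^{-1}\pt K\rho\|_{s+1}\lesssim\|\rho\|_s+\|W\|_{s+r_0}\|\rho\|_0 .
\end{equation}
We thus gain a derivative on $\Sp$ at the price of derivatives in $\f$ only. Define
$$
\rho^{(i+1)}=\D^{-1}\big(\pt K\rho^{(i)}+h-\hat\mu\cdot v^\perp\big),\qquad\rho=\rho^{(S)} .
$$
By induction on $i$, we have $\|\rho^{(i)}\|_s\lesssim\|h\|_s+\|W\|_{s+s_0}\|h\|_{s_0}$ for $0\le s\le i\le S$. This gives \eqref{S1est}.

All the functions to which $\D^{-1}$ is applied have zero mean. Up to terms controlled by \eqref{tail}, in $L^2$ and in $H^{s_0}$ respectively,
$$
\rho^{(0)}-\rho^{(1)}=\D^{-1}e^{(0)},\qquad L\rho+\hat\mu\cdot v^\perp-h=\pt K(\D^{-1}\pt K)^{S-1}(\rho^{(0)}-\rho^{(1)}).
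$$
Now \eqref{S2est} follows from \eqref{gain}.
\end{proof}

\subsection{The full linearized equation}

\begin{pro}\label{AI}
For every odd vector field $g$ there are an even vector field $w$ and a vector $\hat\mu\in\R^d$ such that
\begin{align*}
\|w\|_s+|\hat\mu|&\lesssim\|g\|_{s+s_1}+\|W\|_{s+s_1}\|g\|_{s_1},\qquad0\le s\le S-2s_1,\\
\|F'w+\hat\mu\cdot\partial_\f W-g\|_0&\lesssim\big(\delta^{0.59}+\|\F(W,\mu)\|_{s_1}\big)\|g\|_{s_1}.
\end{align*}
\end{pro}
\begin{proof}
\noindent$\bullet$ {\bf Step 1:} \emph{The normal displacement.}
Let $f=g\wedge T$, which is odd and vanishes at the poles. For an axisymmetric function $\rho_0$ vanishing at the poles, to be chosen below, set
$$
(\rho_1,\hat\mu)=\mathcal S\big(\pt K(\rho_0+\D^{-1}f)\big),\qquad\rho=\rho_0+\D^{-1}f+\rho_1 .
$$
Then $\rho$ is even. It vanishes at the poles, because $\av{\rho_1}_\theta=0$. Furthermore,
\begin{equation}\label{errL}
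L\rho+\hat\mu\cdot v-f=(\D\D^{-1}f-f)+\hat\mu\cdot\av v_\theta+\big(L\rho_1+\hat\mu\cdot v^\perp-\pt K(\rho_0+\D^{-1}f)\big).
\end{equation}

\noindent$\bullet$ {\bf Step 2:} \emph{The areas of the sections.}
We choose $\rho_0$ so that
\begin{equation}\label{area}
\big\langle\B\rho+A^{-1}(\hat\mu\cdot\partial_\f W-g)\big\rangle=0 .
\end{equation}
The left-hand side is the mean of an odd field, so this is an equation in $\mathsf Y^s$. Write its linear part in $\rho_0$ as $\B_*\rho_0+\mathcal R\rho_0$. Since $\pt K_*\rho_0=0$,
$$
\mathcal R\rho_0=\big\langle(\B-\B_*)\rho_0+\B\tilde\rho+A^{-1}\tilde\mu\cdot\partial_\f W\big\rangle,\qquad(\tilde\rho,\tilde\mu)=\mathcal S\big(\pt(K-K_*)\rho_0\big).
$$
Only a mean is needed here, so we may use \eqref{S1est} with the fixed loss of width $\vartheta=\frac12$. Together with Lemma \ref{layer}, this gives
$$
\|\mathcal R\rho_0\|_s\le C\e\big(\|\rho_0\|_s+\|W\|_{\vs,s+s_0}\|\rho_0\|_{s_0}\big),\qquad s_0\le s\le S,
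$$
with $C$ independent of $\delta$. By Lemma \ref{iso}, a Neumann series inverts $\B_*+\mathcal R$, first for $s=s_0$ and then, with a tame bound, for all these $s$. Thus \eqref{area} has a solution, and
$$
\|\rho_0\|_s+\|\rho\|_s+|\hat\mu|\lesssim\|g\|_s+\|W\|_{s+s_0}\|g\|_{s_0}.
$$
Recall that $s_1\ge M+2s_0$. From \eqref{errL}, \eqref{tail}, \eqref{S2est} and Lemma \ref{ker} we deduce
\begin{equation}\label{errL2}
\|L\rho+\hat\mu\cdot v-f\|_{s_0}\lesssim\mathfrak e:=\big(\delta^{0.59}+\|\F\|_{s_1}\big)\|g\|_{s_1}.
\end{equation}

\noindent$\bullet$ {\bf Step 3:} \emph{The tangential displacement.}
Let $\tilde w=\E(\rho/\det A)$, so that $A\tilde w\wedge T=\rho$. Define
$$
h=A^{-1}\big(F'(A\tilde w)+\hat\mu\cdot\partial_\f W-g\big),\qquad u=\mathfrak t(h),\qquad w=A\tilde w-(\D^{-1}u)T .
$$
The field $w$ is even and obeys the first estimate of the proposition. By \eqref{tang} and Lemma \ref{div},
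\begin{equation}\label{res}
F'w+\hat\mu\cdot\partial_\f W-g=A\E(\zeta\cdot h)+(u-\D\D^{-1}u)T-(\D^{-1}u)\pt F .
\end{equation}
By \eqref{norm},
$$
(\det A)\,\zeta\cdot h=L\rho+\hat\mu\cdot v-f-A\tilde w\wedge\pt F,
$$
so \eqref{errL2} bounds the first term of \eqref{res} by $\mathfrak e$. By \eqref{frame} and \eqref{area} we have $\av u=\mathfrak t\av{\Gamma_1\tilde w}$, and $\Gamma_1$ is linear in $\pt F$. With \eqref{tail}, this bounds the second term by $\mathfrak e$. The third term contains the factor $\pt F$ and obeys the same bound.
\end{proof}

\section{Nonlinear iteration}\label{S6}

Set
$$
\delta_0=\e^{9/10},\qquad\delta_{\nu+1}=\delta_\nu^{3/2},\qquad N_\nu=\delta_\nu^{-1/M},\qquad\vs_\nu=\tfrac12+2^{-\nu-1}.
$$
Suppose that $\mu_\nu$ and $\tilde\lambda_\nu$ have been defined on $I$. Starting from $\mathcal G_{-1}=I$, let $\mathcal G_\nu$ be the set of $a\in\mathcal G_{\nu-1}$ at which they satisfy \eqref{mel} with $N=N_\nu$ and with $3\gamma$ in place of $2\gamma$. Put
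$$
\mathcal O_\nu=\{a\in I:\operatorname{dist}(a,\mathcal G_\nu)<N_\nu^{-\tau-2}\}.
$$
The divisors involved have derivative $O(N_\nu)$ in $a$. Hence \eqref{mel} holds on $\mathcal O_\nu$ when $\e$ is small.

\begin{pro}\label{iter}
For small $\e$ there are pairs $(W_\nu,\mu_\nu)$, $\nu\ge0$, starting from $(W_0,\mu^0)$, with the following properties.
\begin{enumerate}
\item $(W_\nu,\mu_\nu)$ is admissible at width $\vs_\nu$, and $\delta_\nu$-reduced on $\mathcal O_\nu$ with data $\Phi_\nu,y_\nu,B_\nu,E_\nu$.
\item $\|W_\nu\|_{\vs_\nu,S}\le\delta_\nu^{-1}$ on $I$, and $\|\F(W_\nu,\mu_\nu)\|_{\vs_\nu,0}\le\delta_\nu$ on $\mathcal O_\nu$.
\item On $I$,
$$
[W_{\nu+1}-W_\nu,\mu_{\nu+1}-\mu_\nu]_{\vs_{\nu+1}}\le\delta_\nu^{0.97},\qquad l^3|(y_{\nu+1}-y_\nu)_{n,l}|\le\delta_\nu^{1/2}.
$$
On $\mathcal O_{\nu+1}$, for $0\le s\le s_0$, we have $|B_{\nu+1}-B_\nu|+|\Phi_{\nu+1}-\Phi_\nu|_{\vs_{\nu+1},s\to s}\le\delta_\nu^{1/2}$.
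\end{enumerate}
\end{pro}
\begin{proof}
For $\nu=0$ take $\Phi_0=\Id$, $y_0=0$, $B_0=0$ and $E_0=\Pi_{N_0}R\Pi_{N_0}$. Then (1) and (2) follow from \eqref{start} and Proposition \ref{NF}.

Assume the construction has reached step $\nu$. We drop the index $\nu$ and write $+$ for $\nu+1$. The losses of width below are fixed fractions of $\vs-\vs_+$. The constants hidden in $\lesssim$ are then at most $C^{\nu+1}$, which is less than $N$ for every $\nu$ if $\e$ is small. The increments in (3) have sums $o(\e^{1/2})$ for $(W,\mu)$ and $o(\e^{1/4})$ for the other quantities. So admissibility and the bounds on $\Phi,y,B$ in Definition \ref{red} will follow from (3).

Choose $\chi_\nu\in C^\infty(I)$ supported in $\mathcal O$, equal to $1$ within distance $\frac12N^{-\tau-2}$ of $\mathcal G_\nu$, and with $C^\kappa$ norm at most $CN^{s_0}$. Since $\mathcal G_{\nu+1}\subset\mathcal G_\nu$, it will equal $1$ on $\mathcal O_+$.

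\smallskip\noindent$\bullet$ {\bf Step 1:} \emph{Correction of the patch.}
By Lemma \ref{layer}, $\|\F\|_{S-s_1}\lesssim\delta^{-1}$. Interpolation gives
\begin{equation}\label{interp}
\|\F\|_{2s_1}\lesssim\delta^{1-4/999},\qquad\|W\|_{2s_1}\lesssim\delta^{-1/999}.
\end{equation}
Proposition \ref{AI} with $g=-\F$ provides $(w,\hat\mu)$ on $\mathcal O$ such that
$$
\|w\|_{s_1}+|\hat\mu|\lesssim\delta^{0.99},\qquad\|w\|_{S-2s_1}\lesssim\delta^{-1},\qquad\|\F+F'w+\hat\mu\cdot\partial_\f W\|_0\lesssim\delta^{1.58}.
$$
With $N'=\delta^{-1/(8s_1)}$, define on $I$
$$
W_+=W+\chi_\nu\Pi_{N'}w,\qquad\mu_+=\mu+\chi_\nu\hat\mu .
$$
The first bound in (3) follows. We also have
$$
\|\Pi_{N'}w\|_S\lesssim\delta^{-5/4},\qquad\|w-\Pi_{N'}w\|_{s_1}\lesssim\delta^2 .
$$
Thus $\|W_+\|_{\vs_+,S}\le\delta_+^{-1}$. Where $\chi_\nu=1$, Taylor's formula gives
$$
\|\F(W_+,\mu_+)\|_0\lesssim\delta^{1.58}+\delta^2+\delta^{1.98}.
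$$
This proves (2) at step $\nu+1$.

\smallskip\noindent$\bullet$ {\bf Step 2:} \emph{Correction of the conjugation.}
Let $[E]$ consist of the diagonal entries of $\av E$ on $\mathcal N$ and of its block on $\mathsf T$. Since $E$ is odd,
$$
[E]=i\hat y+\hat B+Q,\qquad\hat B:\mathsf T^+\to\mathsf T^-,\qquad Q:\mathsf T^-\to\mathsf T^+,
$$
with $\hat y$ real and odd in $n$. Let $E_{\le N}$ be the part of $E$ with $|k|\le N$. On the range of $\Pi_N$ we solve
$$
\D Y-[i\tilde\lambda+B,Y]=E_{\le N}-[E].
$$
Every nonzero block $(k,\jj,\jj')$ of the right-hand side has its index in $\mathcal Z$. On such a block, the operator on the left is $i(k\cdot\mu-\tilde\lambda_\jj+\tilde\lambda_{\jj'})-[B,\cdot]$, and $[B,\cdot]^3=0$. By \eqref{mel} its inverse is $O(N^{\tau_1})$ in $C^\kappa$. The range of $\Pi_N$ has dimension $O(N^2)$. We therefore obtain an even solution with $|Y|_{0\to0}\lesssim N^{s_0}\delta^{3/5}$. Set
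$$
\Phi_+=\Phi(\Id+Y),\qquad y_+=y+\chi_\nu\hat y,\qquad B_+=B+\hat B .
$$
Only degrees $l\le N$ are involved, so the remaining bounds in (3) hold. The sequence $\tilde\lambda_+=\lambda_++y_+$ and the set $\mathcal O_+$ are now defined.

Conjugating the right-hand side of \eqref{conj} by $\Id+Y$ gives
$$
\D-i\tilde\lambda-B-[E]-(\Id+Y)^{-1}\big(E-E_{\le N}+EY-Y[E]\big),
$$
and the last term is $\lesssim\delta$ on $L^2$. Next, by Step 1 and Proposition \ref{NF}(2),
$$
|\mu_+-\mu|+\sup_\jj|(\lambda_+-\lambda)_\jj|+|\Pi_{N_+}R_+\Pi_{N_+}-\Pi_NR\Pi_N|_{0\to0}\lesssim\delta^{0.97}+N^{-M}.
$$
Hence, on $\mathcal O_+$,
\begin{equation}\label{conj+}
\Phi_+^{-1}(\D_+-i\lambda_+-\Pi_{N_+}R_+\Pi_{N_+})\Phi_+=\D_+-i\tilde\lambda_+-B_+-Q-E',
\end{equation}
with $|E'|_{0\to0}\lesssim\delta^{0.97}$. The operator $E'$ is odd. It involves only degrees $l\le N_+$, because on higher degrees both sides equal $\D_+-i\lambda_+$.

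\smallskip\noindent$\bullet$ {\bf Step 3:} \emph{The block $Q$ is negligible.}
Let $x_j=\Phi_+^{-1}\Psi_+^{-1}v_j^\perp$, with $v_j^\perp$ computed at $W_+$. Estimate \eqref{interp} holds at step $\nu+1$, since it uses only admissibility and (2). By Lemma \ref{ker} and Proposition \ref{NF}, the left-hand side of \eqref{conj+} applied to $x_j$ is therefore $\lesssim\delta_+^{0.99}$ in $L^2$.

Take the mean in $\f$. Since $\av{x_j}\in\mathsf T^-$, both $i\tilde\lambda_+$ and $B_+$ annihilate it. We are left with $|Q\av{x_j}|\lesssim\delta^{0.97}$. By \eqref{basis}, the $\av{x_j}$ form a basis of $\mathsf T^-$ close to a fixed one, so $|Q|\lesssim\delta^{0.97}$. Thus $E_+=Q+E'$ satisfies
$$
|E_+|_{\vs_+,0\to0}\le\delta^{0.9}=\delta_+^{3/5},
$$
which closes the induction.
\end{proof}

\section{Main result}\label{S7}

We can now state and prove the precise form of Theorem \ref{intro}.

\begin{theo}\label{main}
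Let $m_1,\dots,m_d$ satisfy {\bf(H)}, let $c_1,\dots,c_d>0$ and $r\ge2$, and let $I\subset(0,\infty)$ be a compact interval. For all small $\e>0$ there is a Borel set $\mathscr C_\e\subset I$, with $|I\setminus\mathscr C_\e|\to0$ as $\e\to0$, with the following property. For every $a\in\mathscr C_\e$ there are $\mu\in\R^d$ and a real analytic map $\f\in\T^d\mapsto Z(\f,\cdot)\in C^r(\Sp;\mathbb C)$ such that:
\begin{enumerate}
\item The numbers $\alpha,\mu_1,\dots,\mu_d$ are rationally independent, $\mu_j=m_j\beta_{m_j,m_j}(a)+O(\e^{1/2})$, and
$$
Z=\zeta+\e\sum_{j=1}^dc_je^{-i\f_j}\bar\zeta^{\,m_j-1}+O(\e^{3/2})\qquad\text{in }C^r(\T^d\times\Sp).
$$
\item Let $D_\f$ be the domain bounded by $\{(aZ(\f,\sigma),\sigma_3):\sigma\in\Sp\}$, and let $\omega=\alpha\m-\mu$. For every $\f$, the function $q(t)=\mathbf 1_{D_{\f-\omega t}}$ solves \eqref{QG}. Its boundary particles follow the curves $t\mapsto(ae^{i\alpha t}Z(\f+\mu t,\sigma),\sigma_3)$.
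\item The map $\f\mapsto D_\f$ is injective, so each of these solutions is dense in a $d$-dimensional torus of patches. For $d\ge2$ it is not a rigid rotation about the vertical axis. For $d\ge3$ it is not periodic in any frame rotating uniformly about that axis.
\item Every solution of the linearized equation $\partial_t\rho=\pt K[Z(\f+\mu t)]\rho$ with $\av{\rho(0)}_\theta=0$ satisfies
$$
\|\rho(t)\|_{L^2}\le C(1+|t|)\|\rho(0)\|_{L^2},\qquad t\in\R .
$$
\end{enumerate}
\end{theo}
\begin{proof}
\noindent$\bullet$ {\bf Step 1:} \emph{Existence.}
Fix $\gamma$ and apply Proposition \ref{iter}. On $I$, the pairs $(W_\nu,\mu_\nu)$ converge for $[\cdot,\cdot]_{1/2}$ to some $(W,\mu)$ with $[W-W_0,\mu-\mu^0]_{1/2}\le\e^{1/2}$. The sequences $\tilde\lambda_\nu$ converge to some $\tilde\lambda$. In $C^\kappa(I)$, and uniformly in $\jj$,
$$
|\mu-\mu_\nu|+|(\tilde\lambda-\tilde\lambda_\nu)_\jj|\le C\delta_\nu^{1/2},\qquad|\tilde\lambda_\jj-\lambda_\jj^0|\le2\e^{1/4}.
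$$
Define
$$
\mathcal G=\Big\{a\in I:\ \big|(k\cdot\mu-\tilde\lambda_\jj+\tilde\lambda_{\jj'})(a)\big|\ge4\gamma(|k|+l+l')^{-\tau}\ \text{ for all }(k,\jj,\jj')\in\mathcal Z\Big\}.
$$
Since $CN_\nu\delta_\nu^{1/2}\le\gamma(3N_\nu)^{-\tau}$, we have $\mathcal G\subset\mathcal G_\nu$ for every $\nu$. Hence $Z=\zeta+\e W$ solves \eqref{F} for $a\in\mathcal G$.

\smallskip\noindent$\bullet$ {\bf Step 2:} \emph{Measure estimate.}
For a triple in $\mathcal Z\setminus\mathcal Z_0$, the divisor is at least $\frac12c_0\min(l,l')^{-2}$, by Proposition \ref{NF}(1) and the bound on $y$. These triples exclude nothing if $\gamma$ is small.

For a triple in $\mathcal Z_0$, let $f$ be the divisor and $f^0$ the unperturbed one, both divided by $1+|k|$. The functions $f^0$ are uniformly bounded in $C^{\kappa+1}(I)$, and $f-f^0=O(\e^{1/4})$ in $C^\kappa(I)$. By Proposition \ref{trans}, $I$ splits into a bounded number of intervals, on each of which $|f^{(j)}|\ge c/2$ for one $j\le\kappa$. On such an interval, the set $\{|f|\le t\}$ has measure at most $Ct^{1/j}$ if $j\ge1$, by the standard sublevel estimate. If $j=0$, it is empty for $t<c/2$. There are $O(2^{p(d+4)})$ triples with $|k|+l+l'<2^{p+1}$. Therefore
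$$
|I\setminus\mathcal G|\le C\gamma^{1/\kappa}\sum_{p\ge0}2^{p(d+4)}2^{-p\tau/\kappa}\le C\gamma^{1/\kappa},
$$
and here $C$ is independent of $\gamma$ and $\e$.

By the same argument, each function $k\cdot\mu+k_0\alpha$ with $(k,k_0)\ne0$ vanishes only on a null set. We remove these sets from $\mathcal G$. Letting $\gamma=\gamma(\e)$ tend to zero slowly enough, we obtain $\mathscr C_\e$. This proves (1), since $s_1\ge r+2$.

\smallskip\noindent$\bullet$ {\bf Step 3:} \emph{The motion of the patch.}
The function $e^{i\alpha t}Z(\f+\mu t,\sigma)$ solves \eqref{CD}. By \eqref{sym} it equals $Z(\f-\omega t,\mathsf R_{\alpha t}\sigma)$, which gives (2). The expansion in (1) yields, in $C^1(\T^d)$,
$$
\int_{D_\f}(x_1-ix_2)^{m_j}dx=\e C_je^{i\f_j}+O(\e^{3/2}),\qquad C_j=\tfrac12c_ja^{m_j+2}\int_{\Sp}|\zeta|^{2m_j}d\sigma>0 .
$$
The arguments of these $d$ moments define a map of $\T^d$ that is $C^1$-close to the identity, hence a diffeomorphism. So $\f\mapsto D_\f$ is injective.

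By (1), the components of $\omega$ are rationally independent. In a frame rotating at speed $\Omega$, the frequency vector is $\omega-\Omega\m$. It cannot vanish if $d\ge2$, and it cannot be a multiple of an integer vector if $d\ge3$. This proves (3).

\smallskip\noindent$\bullet$ {\bf Step 4:} \emph{The linearized flow.}
By \eqref{norm}, the equation in (4) governs the normal displacement. The condition $\av\rho_\theta=0$ says that the areas of the sections are unchanged.

Fix $a\in\mathscr C_\e$ and consider the same equation with $(W_\nu,\mu_\nu)$ in place of $(W,\mu)$. The operators $(\Psi_\nu\Phi_\nu)^{\pm1}$ are uniformly bounded on $L^2_\perp$. By \eqref{LT} and the last assertion of Proposition \ref{NF}, they transform this equation into
$$
\dot x=\big(i\tilde\lambda_\nu+B_\nu+O(\delta_\nu^{3/5})\big)x\qquad\text{in }L^2_\perp .
$$
Since $B_\nu^2=0$, the group generated by $i\tilde\lambda_\nu+B_\nu$ has norm at most $1+|t|$. By Gronwall's lemma, the flow at step $\nu$ has norm at most $C(1+|t|)\exp\big(C\delta_\nu^{3/5}(1+|t|)^2\big)$. The coefficients converge in operator norm, locally uniformly in $t$. Letting $\nu\to\infty$ gives (4).
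\end{proof}

\subsection{Special cases and scope}
For $d=1$ the solutions rotate rigidly, and they are $C^r$ surfaces across the poles. For $m_j=2j$ one obtains patches with two-fold symmetry and any number of frequencies.

At the sphere, $\beta_{n,l}(1)=\frac1{2l+1}$ and all the unperturbed frequencies are rational. The theorem does not assert that $1\in\mathscr C_\e$. Applied on short intervals around $a=1$, it nevertheless shows that invariant tori of every finite dimension accumulate at the spherical vortex.

The areas of the sections are determined by the construction and cannot be prescribed. We make no claim about revolution shapes whose boundary circles turn at different rates.

\appendix

\section{Legendre functions}

\begin{lem}\label{leg}
Formula \eqref{clausen} holds. Moreover, every weak limit of measures $\varpi_{n_i,l_i}(x)\,dx$ with $l_i\to\infty$ vanishes in a neighborhood of $x=\pm1$.
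\end{lem}
\begin{proof}
Let $y=1-x^2$. The addition theorem, for two points at the same height $x$, and the expansion of $P_l$ at $1$ give
$$
\frac{4\pi}{2l+1}\sum_{|n|\le l}p_{|n|,l}^2(x)e^{in\theta}=P_l\big(1-2y\sin^2\tfrac\theta2\big)=\sum_{m=0}^l(-1)^m\binom{l+m}{2m}\binom{2m}my^m\sin^{2m}\tfrac\theta2 .
$$
The $n$-th Fourier coefficient of $\sin^{2m}\frac\theta2$ is $(-1)^n4^{-m}\binom{2m}{m-n}$. Hence, for $n\ge1$,
$$
\varpi_{n,l}=\frac n2\sum_{m=n}^l(-1)^{m-n}\binom{l+m}{2m}\binom{2m}{m-n}4^{-m}\binom{2m}my^m .
$$
In particular $\varpi_{m,m}=\frac m24^{-m}\binom{2m}my^m$, and \eqref{clausen} follows.

For the second claim we may assume that $|n_i|/l_i\to t$. If $t=0$, the total mass tends to zero. If $t>0$, take a smooth cutoff $\phi$ supported in $\{y\le t^2/4\}$ and equal to $1$ near $\pm1$. The function $p=p_{|n|,l}$ solves $-(yp')'+n^2y^{-1}p=l(l+1)p$. Multiplying by $\phi^2p$ and integrating, we get
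$$
\int_{-1}^1\Big(\frac{n^2}y-l(l+1)\Big)\phi^2p^2\,dx\le\int_{-1}^1y\,\phi'^2p^2\,dx\le C .
$$
Thus $\int\phi^2p^2\,dx=O(l_i^{-2})$ along the sequence.
\end{proof}

\section{Potential theory}

\begin{lem}\label{layer}
For smooth $Z$ close to $\zeta$, we have $K[Z]\in\OP^{-1}$ and $H[Z]\in\OP^0$. For each seminorm of these spaces there is $s$ such that both operators are analytic, for that seminorm, as functions of $(a,Z)$ near $I\times\{\zeta\}$ in $\R\times H^s$. If $\eta$ denotes the symbol of $-i\pt$, the principal symbol of $K_*$ is
\begin{equation}\label{pstar}
p_*=\tfrac12\big(a^2|\xi|^2+(1-a^2)\eta^2\big)^{-1/2}.
\end{equation}
Moreover, there is an absolute constant $r_0$ such that, for $Z=\zeta+\e W$ with $W$ near $W_0$ in $\|\cdot\|_{\vs,r_0}$, and for $s\ge0$,
\begin{equation}\label{tame}
\|K[Z]\rho\|_{\vs,s+1}+\|H[Z]\rho\|_{\vs,s}\le C_s\big(\|\rho\|_{\vs,s}+\|W\|_{\vs,s+r_0}\|\rho\|_{\vs,0}\big).
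\end{equation}
The operators $K[Z]-K[\zeta]$ and $H[Z]-H[\zeta]$ satisfy the same bound with an extra factor $\e$.
\end{lem}
\begin{proof}
We allow $X:\Sp\to\R^3$ to be any embedding close to the inclusion. Off the diagonal the kernels are as regular as $X$ and depend analytically on it. In a convex chart,
$$
X(x)-X(x')=\mathsf M(x,x')h,\qquad h=x-x',\qquad\mathsf M(x,x')=\int_0^1dX(x'+th)\,dt .
$$
The kernels are $G(\mathsf Mh)$ and $-J(\nabla_hG)(\mathsf Mh)$. In $h$, the first is homogeneous of degree $-1$, and the second is odd and homogeneous of degree $-2$. Their Fourier transforms in $h\in\R^2$ are smooth away from the origin and homogeneous of degrees $-1$ and $0$. They are holomorphic in $(a,\mathsf M)$ near any point with $a>0$ and $\mathsf M$ real and injective. So both operators are defined by classical amplitudes. Each seminorm of the resulting operator is controlled by finitely many derivatives of the amplitude \cite[Chapter II]{Taylor}, which proves the first two assertions.

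If $g$ is the metric of $\partial\mathscr E_a$ in an orthonormal frame of $\Sp$, the principal symbol of $K_*$ is $\frac12\big(\det g\cdot g^{-1}(\xi,\xi)\big)^{-1/2}$. In the frame of meridians and parallels, $g=\operatorname{diag}(a^2\sigma_3^2+|\zeta|^2,a^2)$. This gives \eqref{pstar}.

In particular, $X\mapsto K(X)\in\mathcal L(L^2,H^1)$ is analytic on a ball of some $H^{r_0}$. By submultiplicativity, its power series also converges in the norms of Section \ref{spaces}. Let $\Omega$ be a generator of the rotations of $\Sp$. The invariance of $d\sigma$ gives
$$
\Omega\big(K(X)\rho\big)=K(X)\Omega\rho+dK(X)[\Omega X]\rho,
$$
and similarly for the differentials of $K$. Applying $s$ generators produces terms
$$
d^pK(X)[\Omega^{j_1}X,\dots,\Omega^{j_p}X]\,\Omega^{j_0}\rho,\qquad j_0+\dots+j_p=s .
$$
Their $H^1$ norm is at most $C\|\rho\|_{j_0}\prod_{i\ge1}\|X\|_{j_i+r_0}$, and interpolation gives \eqref{tame}. For the difference $K[Z]-K[\zeta]$, apply the same argument to $\e\int_0^1dK(\zeta+t\e W)[W]\,dt$. The proof for $H$ is identical.
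\end{proof}

\section{Axisymmetric operators on the sphere}\label{AppC}

We use Egorov's theorem in the following form \cite[Chapter VII]{Taylor}. Let $\mathsf b_t\in\OP^1$ be a smooth family of symmetric operators, and let $\Xi_t$ be the Hamiltonian flow of their principal symbols. The solution of $\partial_tU_t=-i\mathsf b_tU_t$, $U_0=\Id$, is unitary and bounded on every $H^s$. If $P\in\OP^j$ has principal symbol $p$, then $U_t^{-1}PU_t\in\OP^j$ has principal symbol $p\circ\Xi_t$.

In particular, since $e^{2\pi i\Lambda}=-\Id$, the average
$$
\operatorname{Av}P=\frac1{2\pi}\int_0^{2\pi}e^{-is\Lambda}Pe^{is\Lambda}\,ds
$$
belongs to $\OP^j$ and commutes with $\Lambda$. Its principal symbol is the average of $p$ along the geodesic flow \cite{Wein}.

Let $\mathcal P$ be the space of real symmetric operators in $\OP^{-1}$ that commute with the group $O(2)$ generated by the $\mathsf R_t$ and $\iota$.

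\begin{lem}\label{diag}
There are $l_0$ and $c_0>0$, depending only on $I$, with the following property. Let $M'\ge2$ and $a\in I$, and let $P\in\mathcal P$ be close enough to $K_*(a)$. Then there is a real unitary operator $U$, commuting with $O(2)$, such that
$$
U^{-1}PU=P^\flat+P^\sharp,\qquad P^\flat\in\mathcal P,\qquad P^\flat Y_l^n=\tilde\beta_{n,l}Y_l^n,\qquad P^\sharp\in\OP^{-M'},
$$
and
\begin{equation}\label{gap}
\tilde\beta_{n,l}-\tilde\beta_{n,l+1}\ge c_0l^{-2}\qquad\text{for }l\ge\max(l_0,|n|).
\end{equation}
If $P=K_*(a)$, then $U=\Id$ and $P^\sharp=0$. The operators $P^\flat$ and $P^\sharp$ depend smoothly on $(a,P)$. The derivatives of order $j$ of $U^{\pm1}$ in $(a,P)$ are bounded from $H^{s+j}$ to $H^s$. The required closeness, and each of these bounds, involve only finitely many seminorms of $P$.
\end{lem}
\begin{proof}
Symbols are functions on $T^*\Sp\setminus0$, and $\mathsf H_g$ denotes the Hamiltonian field of $g$. The principal symbol $p$ of $P$ is real, even in $\xi$ and invariant under $O(2)$. Put $p_t=p_*+t(p-p_*)$ for $0\le t\le1$.

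\smallskip\noindent$\bullet$ {\bf Step 1:} \emph{The action.}
The rotations $\mathsf R_t$ act freely on $\{p_t=1\}$, and the quotient is a two-sphere. For $t=0$, formula \eqref{pstar} shows that $\eta$ is a function of $\eta/|\xi|$ with positive derivative on this level set. So $\eta$ is a Morse function on the quotient with exactly two critical points, which correspond to the two orientations of the equator. The same is then true for all $t$. Hence the common level sets of $(p_t,\eta)$ are Lagrangian tori, apart from two families of circles.

On each torus set $\ell_t=\frac1{2\pi}\oint\xi\cdot dx$, the integral being taken over the cycle that continues the class of the oriented great circles. Then $\ell_0=|\xi|$, and $\ell_t$ is a function of $(p_t,\eta)$ that is homogeneous of degree one in $\xi$. By the Arnold--Liouville theorem its flow is $2\pi$-periodic on these tori.

Near an exceptional circle, use the coordinates $z=\sigma_3$ and $\theta$, with dual variables $\xi_z$ and $\eta$. For fixed $\eta$, the function $p_t(z,\xi_z,\eta)$ has a nondegenerate maximum $p_{\max}$, and on the level $p_t=\mathsf e$ we have
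$$
\ell_t=|\eta|+\frac1{2\pi}\operatorname{Area}\{(z,\xi_z):p_t(z,\xi_z,\eta)\ge\mathsf e\}.
$$
By the Morse lemma with parameters, this area is the integral of a smooth positive density over a disc of radius $(p_{\max}-\mathsf e)^{1/2}$. It extends to a smooth even function of the radius. It is therefore a smooth function of $p_{\max}-\mathsf e$ up to $0$, with positive derivative.

Thus $\ell_t$ is smooth everywhere, and its flow is $2\pi$-periodic by continuity. It is even in $\xi$, invariant under $O(2)$, and close to $|\xi|$. We can write $p_t=f_t(\ell_t,\eta)$, with $f_t$ smooth and $\partial_\ell f_t<0$.

\smallskip\noindent$\bullet$ {\bf Step 2:} \emph{The principal symbol.}
Consider a smooth family, indexed by $t$, of $2\pi$-periodic orbits of $\ell_t$. By homogeneity, $\int_0^{2\pi}(\xi\cdot\dot x-\ell_t)\,ds=0$ on each of them. Orbits are critical points of this functional. Differentiating in $t$, we find that $\partial_t\ell_t$ has zero mean on every orbit.

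If $g$ has zero mean on the orbits of $\ell_t$, then
$$
\mathcal I_tg:=\frac1{2\pi}\int_0^{2\pi}(s-\pi)\,g\circ\exp(s\mathsf H_{\ell_t})\,ds\qquad\text{solves}\qquad\mathsf H_{\ell_t}\mathcal I_tg=g .
$$
Let $\Xi_t$ be the Hamiltonian flow of $\mathcal I_t\partial_t\ell_t$. Then $\ell_t\circ\Xi_t=|\xi|$ and $\eta\circ\Xi_t=\eta$.

The symbol $\mathcal I_t\partial_t\ell_t$ is homogeneous of degree one, invariant under $O(2)$ and odd in $\xi$. Using a fixed linear quantization and symmetrizing, we quantize it by a symmetric operator $\mathsf b_t$ that commutes with $O(2)$ and for which $i\mathsf b_t$ is real. By Egorov's theorem, $P_1=U_1^{-1}PU_1$ belongs to $\mathcal P$ and has principal symbol $f_1(|\xi|,\eta)$. Consequently $P_1-\operatorname{Av}P_1\in\OP^{-2}$.

\smallskip\noindent$\bullet$ {\bf Step 3:} \emph{Lower order terms.}
Suppose that $P_1-\operatorname{Av}P_1\in\OP^{-j}$ for some $j\ge2$, and let $g$ be its principal symbol. Then $g$ has zero geodesic mean. Let $\mathsf x\in\OP^{2-j}$ be real and skew-symmetric, commute with $O(2)$, and have principal symbol $-i\,\mathcal I_0g/\partial_\ell f_1$. On rotation invariant symbols we have $\mathsf H_{f_1(|\xi|,\eta)}=\partial_\ell f_1\,\mathsf H_{|\xi|}$. So $[P_1,\mathsf x]$ has principal symbol $-g$, and the higher commutators lie in $\OP^{1-2j}\subset\OP^{-j-1}$. Hence
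$$
e^{-\mathsf x}P_1e^{\mathsf x}-\operatorname{Av}P_1\in\OP^{-j-1}.
$$
Replacing $P_1$ by $e^{-\mathsf x}P_1e^{\mathsf x}$ therefore raises $j$ by one. After finitely many steps we obtain $U$, and we set $P^\flat=\operatorname{Av}(U^{-1}PU)$. This operator commutes with $\Lambda$ and $\pt$, so it is diagonal. If $P=K_*$, all the generators vanish.

The construction consists of finitely many applications of the implicit function theorem, the Morse lemma, flows over bounded times, the symbolic calculus and Egorov's theorem. Each is smooth in its data, and each seminorm of its output and of its differentials is controlled by finitely many seminorms of the input. Derivatives of $U_1$ with respect to a parameter are given by
$$
\partial U_1=-iU_1\int_0^1U_t^{-1}(\partial\mathsf b_t)U_t\,dt,
$$
so each costs one Sobolev derivative. This proves the assertions on the dependence on $(a,P)$.

\smallskip\noindent$\bullet$ {\bf Step 4:} \emph{The gaps.}
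Consider the raising operator
$$
\mathsf A=\frac1{2\pi}\int_0^{2\pi}e^{-is}e^{is\Lambda}\sigma_3e^{-is\Lambda}\,ds\in\OP^0 .
$$
It commutes with $\pt$ and satisfies $[\Lambda,\mathsf A]=\mathsf A$. The three-term recurrence for Legendre functions gives
$$
\mathsf AY_l^n=\mathsf a_{n,l}Y_{l+1}^n,\qquad\mathsf a_{n,l}^2=\frac{(l+1)^2-n^2}{(2l+1)(2l+3)}\ge\frac1{2l+3}.
$$
Let $\mathsf g\in\OP^{-2}$ be symmetric with principal symbol $\partial_\ell f_1(|\xi|,\eta)<0$. Comparing principal symbols shows that $[P^\flat,\mathsf A]-\mathsf g\mathsf A\in\OP^{-3}$. Apply this operator to $Y_l^n$, take the scalar product with $Y^n_{l+1}$, and divide by $\mathsf a_{n,l}$. With G\aa rding's inequality we get
$$
\tilde\beta_{n,l+1}-\tilde\beta_{n,l}=(\mathsf gY_{l+1}^n,Y_{l+1}^n)_{L^2}+O(l^{-5/2})\le-c\,l^{-2}+Cl^{-5/2}.
$$
As $P\to K_*(a)$, the operators $P^\flat$ and $\mathsf g$ converge to those of $K_*(a)$. So, for $P$ close enough, $c$ and $C$ depend only on $I$, and not on $M'$. This proves \eqref{gap}.
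\end{proof}

\end{document}
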